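\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dv}{div}
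\DeclareMathOperator{\Imm}{Im}

\title[Collapsing Zoll three-spheres]{Every Riemannian two-sphere is a quotient of a three-sphere with a Zoll family of minimal spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that every Riemannian two-sphere is the quotient, by a free isometric circle action, of a Riemannian three-sphere that contains a Zoll family of embedded minimal spheres. The orbits can have any sufficiently small length, and the metrics descend to $\RP^3$. More precisely, among the connection metrics on the Hopf bundle with a given base, bounded curvature form and fibres of a given small length, exactly one admits a Zoll family. Its connection converges to the Levi-Civita connection of the base as the fibres shrink.

It follows that the round three-sphere can be deformed, through metrics with Zoll families, to a metric arbitrarily close to any Riemannian two-sphere in the Gromov--Hausdorff distance. In contrast with Zoll surfaces, three-spheres with a Zoll family of given area can have arbitrarily large diameter and arbitrarily many disjoint stable minimal surfaces.
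\end{abstract}

\maketitle

\section{Introduction}

A Riemannian surface is \textit{Zoll} when its geodesics are simple closed curves of a common length. There are many such metrics on $\S^2$. Zoll's spheres of revolution \cite{Zoll} depend on a function of one variable, Guillemin's deformations of the round metric \cite{Gui} depend on a function of two variables, and LeBrun and Mason \cite{LM1,LM2} obtained large deformations by twistor methods. Still, the Zoll condition restricts the geometry severely. If the geodesics have length $2\pi$, the diameter is at most $\pi$ and no closed geodesic is stable. On $\RP^2$ only the round metrics are Zoll (see \cite{Bes}).

Ambrozio, Marques and Neves \cite{AMN} carried this notion over to minimal hypersurfaces. A \textit{Zoll family} in a closed Riemannian manifold is a smooth family of closed connected embedded minimal hypersurfaces such that each tangent hyperplane of the manifold is tangent to exactly one member, which depends smoothly on the hyperplane. We write $\cZ$ for the set of metrics that admit a Zoll family. By work of Martins \cite{Mar} (see also Lange \cite{Lan}), only spheres and real projective spaces carry such metrics. In dimension three, $\cZ$ has a variational meaning. It is the set of metrics whose four spherical widths on $\S^3$, or four projective widths on $\RP^3$, are equal \cite{AMN2,Mar,Wan}.

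What can a metric in $\cZ$ look like? To our knowledge, the examples found so far in dimensions greater than two are of two kinds. The metrics for which all equators are minimal form an explicit finite-dimensional family, which contains the homogeneous three-spheres \cite{AMN,Amb}. All the others are small perturbations of the canonical metric. They were first constructed in \cite{AMN}. Ambrozio and Guajardo \cite{AG} made the construction equivariant, and obtained examples in Euclidean space, on projective spaces, and with prescribed symmetries (see also \cite{Lan}). As they point out, their examples, unlike those of Zoll, are confined to a neighbourhood of the round sphere. \\

We show that, far from the round metric, Zoll families in dimension three are compatible with a completely arbitrary two-dimensional geometry.

\begin{thm}\label{thmA}
Let $h$ be any smooth Riemannian metric on $\S^2$. For every sufficiently small $\ep>0$ there is a smooth metric $g_\ep$ on $\S^3$ such that:
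\begin{itemize}
\item[$i)$] The Hopf action is isometric, its orbits have length $2\pi\ep$, and the quotient is isometric to $(\S^2,h)$.
\item[$ii)$] $(\S^3,g_\ep)$ contains a Zoll family of embedded minimal spheres parametrized by $\RP^3$. It descends to a Zoll family of embedded minimal projective planes in $\RP^3$.
\end{itemize}
As $\ep\to0$, $(\S^3,g_\ep)$ converges to $(\S^2,h)$ in the Gromov--Hausdorff distance with bounded sectional curvature, and the area of the minimal spheres tends to $2\area(\S^2,h)$.
\end{thm}

The metrics $g_\ep$ are canonically associated with $h$. Let $\pi:\S^3\to\CP^1$ be the Hopf map, and let $h_0$ be the Fubini--Study metric of curvature $4$. By uniformization, we may assume that $h=e^{2\lambda}h_0$. A connection form $\eta$ on the Hopf bundle, with curvature $\Omega$ given by $d\eta=\pi^*\Omega$, defines the \textit{connection metric}
\begin{equation}\label{eqKK}
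\pi^*h+\ep^2\,\eta\otimes\eta.
\end{equation}
Gauge equivalent connections give isometric metrics. The next theorem classifies the collapsed connection metrics that lie in $\cZ$.

\begin{thm}\label{thmB}
There is an integer $r$ with the following property. Given a compact set $\mathcal K\subset C^\infty(\CP^1)$ and $R>0$, there are $\ep_0>0$ and smooth connections $\eta_{\lambda,\ep}$, for $\lambda\in\mathcal K$ and $0<\ep<\ep_0$, such that, with $h=e^{2\lambda}h_0$:
\begin{itemize}
\item[$i)$] The metric \eqref{eqKK} defined by $\eta_{\lambda,\ep}$ belongs to $\cZ$.
\item[$ii)$] Every connection with $\|\Omega\|_{C^r}\le R$ whose metric \eqref{eqKK} belongs to $\cZ$ is gauge equivalent to $\eta_{\lambda,\ep}$.
\item[$iii)$] In the $C^\infty$ topology, $\eta_{\lambda,\ep}$ is continuous in $(\lambda,\ep)$, and its curvature converges to $\frac12K_h\,dA_h$ as $\ep\to0$. Here $K_h$ is the Gaussian curvature of $h$.
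\end{itemize}
\end{thm}

If we regard $\RP^3$ as the unit tangent bundle of $(\S^2,h)$, the limit in $iii)$ is the Levi-Civita connection. Thus the Sasaki metric of any two-sphere, once its fibres are made short, acquires a Zoll family after a small correction of the connection.

All these metrics lie in the path component of the round metric:

\begin{thm}\label{thmC}
Given a metric $h$ on $\S^2$ and $\delta>0$, there is a continuous path in $\cZ$ from the canonical metric of $\S^3$ to a metric at Gromov--Hausdorff distance less than $\delta$ from $(\S^2,h)$. The same holds on $\RP^3$.
\end{thm}

In particular, the restrictions on Zoll surfaces recalled above have no counterpart for three-spheres with equal spherical widths.

\begin{cor}\label{corD}
For every positive integer $N$ there is a metric on $\S^3$ with a Zoll family of minimal spheres of area $4\pi$ that has diameter greater than $N$, has scalar curvature less than $-N$ somewhere, and contains $N$ disjoint, embedded, strictly stable minimal tori.
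\end{cor}

Let us describe the proof. Each equator of $\S^3$ contains one Hopf fibre, over a point $b$, and covers the rest of the base twice. When the fibres are short, the equator looks like a helicoid near that fibre. Elsewhere the minimal surface equation is, to leading order, a conformally invariant linear equation. For this reason the equators are almost minimal for \emph{every} conformal factor $\lambda$, provided the connection is written as $\eta_0+\pi^*(*dv)$, where $\eta_0$ is the standard one. We correct them to spheres that are minimal up to three Lagrange multipliers, and find that their areas are
\begin{equation}\label{eqheur}
\mathrm{const}+2\pi\ep^2\big(\lambda(b)+2v(b)\big)+O(\ep^3).
\end{equation}
These spheres form a Zoll family exactly when their area does not depend on $b$. By \eqref{eqheur}, this is almost true for $v=-\lambda/2$, which is the Levi-Civita connection.

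The difficulty is to make the area exactly constant. Its derivative with respect to $v$ is a generalized Funk transform. At scale $\ep$ it resembles a convolution with a positive definite kernel. It is, however, a Fourier integral operator, and at very high frequencies it need not be close to the convolution. We prove that its inverse satisfies tame estimates \emph{uniformly in $\ep$}, and conclude by the Nash--Moser theorem.

The strategy of making the areas constant by inverting a Funk transform in a Nash--Moser scheme is due to Guillemin \cite{Gui} and to Ambrozio, Marques and Neves \cite{AMN}. Area-minimizing sections of circle bundles that contain isolated fibres were studied by Chac\'on and Johnson \cite{CJ}, and minimal surfaces with helicoidal cores and nearly horizontal sheets were built by Traizet and Weber \cite{TW}. The second term of \eqref{eqheur} is a renormalized vortex energy of the kind found in \cite{BBH,IJ}. The use of Cheng's nodal theorem to control tangent planes follows \cite{DM,MMPR}. Our argument is specific to a two-dimensional base, and we do not obtain an analogue in higher dimensions.

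\subsection{Plan of the paper}
Section \ref{secprelim} introduces the coordinates, the helicoidal model and the norms. In Section \ref{secconstr} we construct the almost minimal spheres, characterize $\cZ$ in terms of their areas, invert the Funk transform and solve the nonlinear equation. Section \ref{secproofs} contains the uniqueness argument and the proofs of the results stated above. A lemma on Fourier integral operators is proved in the Appendix.

\section{Preliminaries and notations}\label{secprelim}

\subsection{Connection metrics}
Let $\S^3\subset\C^2$, $B=\CP^1$, $\pi(z)=[z_1:z_2]$ and $o=[1:0]$. The standard connection $\eta_0=\Imm(\bar z_1dz_1+\bar z_2dz_2)$ has curvature $2\,dA_0$, where $dA_0$ is the area form of $h_0$, and $\int_B2\,dA_0=2\pi$. In a holomorphic coordinate $x_1+ix_2$, the Hodge star is given by $*dx_1=dx_2$ and $*dx_2=-dx_1$. By the Hodge decomposition, every connection is gauge equivalent to
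\[
\eta=\eta_0+\pi^*(*dv),\qquad \Omega=(2+\Delta_{h_0}v)\,dA_0,
\]
for a function $v$ that is unique up to a constant. If $v=-\lambda/2$, then $\Omega=\frac12K_hdA_h$.

We write $p=(\lambda,v)$, and denote the metric \eqref{eqKK} by $g_p$. The group $G=SU(2)$ commutes with the Hopf action and preserves $h_0$ and $\eta_0$. Hence $\sigma^*g_p=g_{p\circ\sigma}$ for $\sigma\in G$.

In the coordinates $W=z_2/(\ep z_1)$ and $\theta=\arg z_1$,
\begin{equation}\label{eqcore}
\ep^{-2}g_p=\frac{e^{2\lambda}|dW|^2}{(1+\ep^2|W|^2)^2}+\Big(d\theta+\frac{\ep^2\Imm(\overline WdW)}{1+\ep^2|W|^2}+*dv\Big)^2,
\end{equation}
where $\lambda$ and $v$ are evaluated at $[1:\ep W]$. On bounded sets this differs by $O(\ep)$, with all derivatives, from the flat metric $\ell^2|dW|^2+d\theta^2$, where $\ell=e^{\lambda(o)}$.

\subsection{Graphs over an equator}
Let $S$ be the sphere obtained by adding two points to the cylinder $\{(x,t)\}=\R\times\R/2\pi\Z$, with $q=e^{it}/x$ as a coordinate on each of the two \textit{ends} $\pm x\ge1$. We orient $S$ by $dt\wedge dx$, so that $q$ is a positive coordinate on the end $x\ge1$. A function on $S$ is \textit{odd} if it changes sign under the involution $\iota(x,t)=(-x,t+\pi)$.

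Fix a smooth even function $\kappa(x)\ge0$ supported in $(-1,1)$, and a smooth odd function $\psi(x)$ equal to $1$ for $x\ge1$, such that $\kappa+x\psi>0$ everywhere. Given a function $u$ on $S$, define $F_u:S\to\S^3$ by
\begin{equation}\label{eqgraph}
W=(x+i\kappa u)e^{-it},\qquad \theta=t+\psi u.
\end{equation}
On the ends, this reads
\begin{equation}\label{eqend}
F_u=\pm e^{\pm iu}\,(q,\ep)/\varpi,\qquad \varpi=(\ep^2+|q|^2)^{1/2}.
\end{equation}
So $F_u$ extends smoothly to the added points, and on the ends its projection $[q:\ep]$ does not depend on $u$. The map $F_0$ parametrizes the equator $\Imm z_2=0$.

The map $(x,s)\mapsto e^{i\psi s}(x+i\kappa s)$ embeds a strip $|s|\le\delta_0$ in $\C$, and its value at $s=u$ is $e^{i\theta}W$. Therefore $F_u$ is an embedding whenever $|u|\le\delta_0$, where $\delta_0$ does not depend on $\ep$. Also $F_{-u\circ\iota}=-F_u\circ\iota$, so the image of $F_u$ is antipodally symmetric if $u$ is odd. By this symmetry, it suffices to write formulas on the end $x\ge1$.

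Fix a metric $\gamma$ on $S$ that equals $|dq|^2$ on the ends and is invariant under $\iota$ and translations of $t$. Integrals of functions on $S$ are taken with respect to $\gamma$. For $\sigma\in G$, define the Euler--Lagrange operator $\cH_\sigma$ by
\[
\frac d{ds}\Big|_{s=0}\area\big(F_{u+s\dot u},\,\ep^{-2}g_{p\circ\sigma}\big)=\int_S\cH_\sigma(u)\,\dot u.
\]
On the end $x\geq 1$, write $\lambda$ and $v$ for their values at $\sigma[q:\ep]$. By \eqref{eqend}, the induced metric there is $e^{2\lambda}\varpi^{-4}|dq|^2+\beta^2$, where
\[
\beta=(\sigma F_u)^*\eta=*d(\log\varpi+v)+du.
\]
Its area element is $e^{2\lambda}\varpi^{-4}\nu^{-1}dA_\gamma$, with $\nu=(1+e^{-2\lambda}\varpi^4|\beta|^2)^{-1/2}$. Here norms and divergences are Euclidean in $q$. We may write
\begin{equation}\label{eqN}
(\nu-1)\beta=\varpi\,N(\varpi^2,\lambda,\varpi\beta)
\end{equation}
for a fixed smooth $\R^2$-valued function $N$. Since $\beta-du$ is divergence-free,
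\begin{equation}\label{eqH}
\cH_\sigma(u)=-\dv(\nu\beta)=-\Delta u-\dv\big(\varpi\,N(\varpi^2,\lambda,\varpi\beta)\big).
\end{equation}

\subsection{The helicoid}
In the flat metric $\ell^2|dW|^2+d\theta^2$, formula \eqref{eqgraph} with $u=0$ describes a helicoid, which is minimal. Let $\cL_\ell$ be the linearization at $u=0$ of the corresponding Euler--Lagrange operator. On the ends, that operator is \eqref{eqH} with $\ep=0$. Put
\[
(j_0,j_1,j_2)=\frac{(x,\cos t,\sin t)}{\kappa+x\psi},\qquad (e_0,e_1,e_2)=\kappa\cdot(x,\cos t,\sin t).
\]
These are smooth odd functions on $S$, and the matrix $(\int_Se_ij_l)$ is diagonal and invertible. We call $u$ \textit{balanced} if $\int_Sue_i=0$ for $i=0,1,2$.

\begin{lem}\label{lemhelicoid}
$\cL_\ell$ is a self-adjoint elliptic operator with smooth coefficients on $S$. Its kernel is spanned by $j_0,j_1,j_2$, and its quadratic form is non-negative on odd functions.
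\end{lem}

\begin{proof}
In a parallel orthonormal frame, the unit normal of the helicoid is $(x,\ell^{-1}\cos t,\ell^{-1}\sin t)/\sqrt{\ell^{-2}+x^2}$. This Gauss map extends to a diffeomorphism $S\to\S^2$ that carries $\iota$ to the antipodal map. The variation $\dot u$ has normal component $\phi=\dot u\,(\kappa+x\psi)/\sqrt{\ell^{-2}+x^2}$, and the factor multiplying $\dot u$ is smooth, positive and even on $S$. Since the Gauss map of a minimal surface is conformal, the second variation of area is $\int_{\S^2}(|\nabla\phi|^2-2\phi^2)$. The assertions follow from the spectrum of the round sphere.
\end{proof}

\subsection{Norms and conventions}
Extend $\varpi$ to $S$ by $\varpi^2=\ep^2+\varpi_0^2$, where $\varpi_0(x)$ is a fixed smooth positive even function equal to $1/|x|$ for $|x|\ge1$. The metrics $\hat\gamma=\varpi^{-2}\gamma$ have bounded geometry, uniformly for $0<\ep\le1$. All $C^k$ and H\"older norms on $S$ refer to $\hat\gamma$. On $G\times S$ we use its product with the round metric of $G$. Set
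\[
\|u\|_{\cX^k}=\sup|u|+\|\varpi^{-1/2}du\|_{C^{k+1,1/2}},\qquad \|f\|_{\cY}=\|\varpi^{3/2}f\|_{C^{0,1/2}},
\]
and $\cX=\cX^0$. Norms of functions on $B$ refer to $h_0$.

Let $m_1\ge2$ be the universal integer of Lemma \ref{lemFIO} below, and let $m_0=m_1+10$. We fix an arbitrary $R>0$ and work with smooth pairs in the set
\[
\cU=\{p:\|p\|_{C^{m_0}}<R\}.
\]
Throughout Section \ref{secconstr}, $p\in\cU$ and $\ep$ is smaller than a constant depending only on $R$. The constants $C$ and $C_k$ may depend on $R$, but \emph{not on $\ep$ or $p$}.

A function on a subset of $G\times S$, depending on $p$ and $\ep$, is called \textit{tame} if its $C^k$ norm is at most $C_k(1+\|p\|_{C^{k+10}})$ for every $k$. Products and smooth functions of tame functions are tame, by the interpolation inequalities (see \cite{Ham}, Part II, Section 2.2).

\section{Construction}\label{secconstr}

\subsection{Almost minimal spheres}

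\begin{lem}\label{lemH}
With $\ell=e^{\lambda(\sigma o)}$, we have:
\begin{itemize}
\item[$i)$] $\|\varpi\,\cH_\sigma(0)\|_{C^k(G\times S)}\le C_k\,\ep\,(1+\|p\|_{C^{k+4}})$ for every $k$.
\item[$ii)$] $D\cH_\sigma(0)-\cL_\ell:\cX\to\cY$ has norm at most $C\ep$.
\item[$iii)$] The second derivative of $\cH_\sigma:\cX\to\cY$ is bounded by $C$ on the ball $\|u\|_{\cX}\le\delta_0$.
\end{itemize}
\end{lem}

\begin{proof}
On $|x|\le2$ everything follows from \eqref{eqcore}, because \eqref{eqgraph} does not involve $\ep$ and the helicoid is minimal for every $\ell$.

On the ends we use \eqref{eqH}. The point $[q:\ep]$ is at distance $O(\ep/\varpi)$ from $o$, and its $\hat\gamma$-derivatives of positive order are $O(\ep/\varpi)$. So the arguments of $N$ are bounded in the relevant norms, which gives $iii)$. Moreover, for $u=0$ and $|q|\ge\ep$, these arguments and the ratio $\varpi/|q|$ differ from their values at $\ep=0$ by $O(\ep/\varpi)$. The same is true of their derivatives on $G\times S$, with bounds that involve at most two extra derivatives of $p$. Since $\dv(\varpi N)$ vanishes at $\ep=0$, it is $O(\ep/\varpi)$ in this region. For $|q|\le2\ep$ it is $O(1)$, which is again $O(\ep/\varpi)$. This proves $i)$.

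Finally, $D\cH_\sigma(0)\dot u=-\dv(A_\ep\nabla\dot u)$, where $A_\ep=I+\varpi^2\partial_3N$. The matrix $A_0$ is smooth and $A_0-I=O(|q|^2)$. The same comparison in the two regions gives $A_\ep-A_0=O(\ep\varpi)$, with its $\hat\gamma$-derivatives. This proves $ii)$.
\end{proof}

\begin{lem}\label{lemlinear}
For $|\log\ell|\le R$ and $f\in\cY$, there is a unique pair of a balanced $u\in\cX$ and $c\in\R^3$ with $\cL_\ell u-\sum c_ie_i=f$. Moreover $\|u\|_{\cX}+|c|\le C\|f\|_{\cY}$.
\end{lem}

\begin{proof}
Let $\|f\|_{\cY}=1$, so that $|f|\le\varpi^{-3/2}$ and $\|f\|_{L^1}\le C$. There is a unique $c$ for which $f+\sum c_ie_i$ is orthogonal to the kernel of $\cL_\ell$. Apply the Green operator of $\cL_\ell$, and add the unique element of the kernel that makes the result balanced. The Green function has a logarithmic singularity, and its gradient is bounded by $C/\mathrm{dist}_\gamma$. By scaling,
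\[
\int_{\C}\frac{(\ep^2+|q'|^2)^{-3/4}}{|q-q'|}\,dA(q')\le C(\ep^2+|q|^2)^{-1/4}.
\]
Hence $|u|\le C$ and $|du|_\gamma\le C\varpi^{-1/2}$. The remaining bounds follow from Schauder estimates on unit balls of $\hat\gamma$. On the ends we apply them to $u$ minus its value at the centre of the ball, as $\cL_\ell$ has no zeroth order term there.
\end{proof}

\begin{prop}\label{propleaves}
There is $\delta_1>0$ such that, for every $\sigma\in G$, there is a unique balanced function $u_\sigma$ with $\|u_\sigma\|_{\cX}\le\delta_1$ that solves
\begin{equation}\label{eqLS}
\cH_\sigma(u_\sigma)=\sum c_i(\sigma)e_i
\end{equation}
for some $c(\sigma)\in\R^3$. It is smooth and odd, and it depends smoothly on $\sigma$, $p$ and $\ep$. For every $k$,
\begin{equation}\label{equ}
\sum_{i+j\le k+1}\|\nabla^i_\sigma u_\sigma\|_{\cX^j}\le C_k\,\ep\,(1+\|p\|_{C^{k+10}}).
\end{equation}
If $p$ depends on a real parameter, the same estimate holds when derivatives in that parameter are counted on both sides.
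\end{prop}

\begin{proof}
Lemmas \ref{lemH} and \ref{lemlinear} and the contraction principle give existence, uniqueness and $\|u_\sigma\|_{\cX}+|c|\le C\ep$. They also show that Lemma \ref{lemlinear} holds with $D\cH_\sigma(u_\sigma)$ in place of $\cL_\ell$. Smoothness follows from elliptic regularity and the implicit function theorem. The antipodal map is an isometry, so $-u_\sigma\circ\iota$ is also a solution, and $u_\sigma$ is odd.

To prove \eqref{equ}, we may take $k\ge1$. Put $\Theta=(1+\|p\|_{C^{k+10}})^{1/k}$. By interpolation, $\|p\|_{C^{j+10}}\le C_k\Theta^j$ for $0\le j\le k$. We show by induction that the terms in \eqref{equ} of total order $n$, where $1\le n\le k+1$, are at most $C_k\ep\Theta^{n-1}$, and likewise for the derivatives of $c$.

Differentiate \eqref{eqLS} $n$ times. The top order derivative of $u$ solves the linearized equation, with a right-hand side made of two kinds of terms. The term in which no derivative falls on $u$ has $\cY$ norm at most $C_k\ep\Theta^{n-1}$, by Lemma \ref{lemH} $i)$ and the bound on $\|u_\sigma\|_{\cX}$. Each other term contains $l\ge1$ derivatives of $u$, of orders $1\le n_1,\dots,n_l<n$ beyond those counted in $\cX$, and a coefficient that has been differentiated at most $n-\sum n_i+l$ times. The coefficient is bounded by $C_k\Theta^{n-\sum n_i+l-1}$, and the other factors by $C_k\ep\Theta^{n_i-1}$. So this term is also at most $C_k\ep\Theta^{n-1}$. The weights cause no loss, because by \eqref{eqH} the nonlinear terms on the ends are bounded even before multiplication by $\varpi^{3/2}$. We now estimate $\nabla_\sigma^nu$ and $\nabla^n_\sigma c$ by Lemma \ref{lemlinear}, and the derivatives that include a direction along $S$ by interior Schauder estimates. An additional parameter is treated exactly like $\sigma$.
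\end{proof}

We obtain antipodally symmetric embedded spheres
\[
\Sigma_\sigma=\sigma F_{u_\sigma}(S),\qquad \Sigma_{-\sigma}=\Sigma_\sigma .
\]
A diagonal element of $G$ is the product of an element of the Hopf action and a matrix $\mathrm{diag}(e^{is},1)$. The first is an isometry of every $g_p$, and the second acts on the graphs \eqref{eqgraph} by translating $t$. By uniqueness, multiplying $\sigma$ on the right by a diagonal matrix moves $\Sigma_\sigma$ by the Hopf action and translates its parameter $t$. For this reason, the integrals over $S$ or $B$ that we associate with $\sigma$ in the definitions of $\cA$, $\cC$ and $\cR$ below depend only on the point $\sigma o$. We regard them as functions on $B$.

\subsection{The area operator}
Define $\cA(p)\in C^\infty(B)$ by
\begin{equation}\label{eqA}
\cA(p)(\sigma o)=\frac{\area(\Sigma_\sigma,g_p)-2\area(B,h)}{2\ep^2}+\int_B\Big(2v-\frac12|dv|^2\Big)dA_0.
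\end{equation}
Only the area of $\Sigma_\sigma$ depends on $\sigma$. The other terms are chosen to simplify the derivatives of $\cA$.

\begin{prop}\label{propcriterion}
The metric $g_p$ belongs to $\cZ$ if and only if $\cA(p)$ is constant. In that case $\{\Sigma_\sigma\}$, $\sigma\in G/\{\pm1\}=\RP^3$, is a Zoll family.
\end{prop}

\begin{proof}
Regard $X\in\mathfrak{su}(2)$ as a vector field on $\S^3$. Along $F_{u_\sigma}$, it equals $j_X\,\partial_uF$ plus a tangent vector, for a function $j_X$ on $S$. The variation $s\mapsto\Sigma_{\sigma e^{sX}}$ is then represented by the odd function $J_X=j_X+\dot u$, where $\dot u=\frac d{ds}|_{0}\,u_{\sigma e^{sX}}$ is balanced.

The generator of $\mathrm{diag}(e^{-is},e^{is})$ is $\partial_\theta$ plus a field tangent to $F_0(S)$, and its expression in $(W,\theta)$ does not involve $\ep$. If $X$ is off-diagonal, $\ep X$ converges to a translation of $W$. So, for a suitable basis depending on $\ep$, the three functions $j_X$ converge to $j_0,j_1,j_2$ on the support of $\kappa$. Consequently
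\begin{equation}\label{eqiso}
X\longmapsto\Big(\int_SJ_Xe_i\Big)_i=\Big(\int_Sj_Xe_i\Big)_i\quad\text{is an isomorphism onto }\R^3.
\end{equation}
By \eqref{eqLS}, the derivative of $\cA$ along this variation is $\frac12\sum c_i\int_SJ_Xe_i$. Thus $\Sigma_\sigma$ is minimal if and only if $\sigma o$ is a critical point of $\cA(p)$.

Suppose that $\cA(p)$ is constant. Then every $\Sigma_\sigma$ is minimal, and $J_X$ is a non-zero Jacobi field for $X\neq0$. We claim that $J_X$ and $dJ_X$ have no common zero.

The coefficients of the second variation form of $\Sigma_\sigma$ differ by $O(\ep)$ from those of the form of $\cL_\ell$, as in the proof of Lemma \ref{lemH}. By Lemma \ref{lemhelicoid}, the latter form is coercive on the odd balanced functions in $H^1(S,\gamma)$, so the former is too. By \eqref{eqiso}, every odd function is the sum of a balanced one and some $J_X$. Hence the second variation of $\Sigma_\sigma$ is non-negative on all odd functions.

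Let $D$ be a nodal domain of $J_X$. The function equal to $J_X$ on $D\cup\iota D$ and to zero elsewhere is odd and has zero second variation, so it is a Jacobi field. By unique continuation, $D$ and $\iota D$ are the only nodal domains. On the other hand, a non-zero solution of $\Delta\phi+V\phi=0$ on a sphere that vanishes to second order at a point has at least three nodal domains \cite{Che}. This proves the claim.

Consider the map from $G\times S$ to the unit tangent bundle of $(\S^3,g_p)$ that sends $(\sigma,y)$ to the unit normal of $\Sigma_\sigma$ at $\sigma F_{u_\sigma}(y)$, on the side of increasing $u$. If $(X,Y)$ is in the kernel of its differential, then $J_X$ and $dJ_X$ vanish at $y$. So $X=0$, and then $Y=0$. Both manifolds are diffeomorphic to $\S^3\times\S^2$, so this local diffeomorphism is a diffeomorphism. The points $(\sigma,y)$ and $(-\sigma,\iota y)$ go to opposite vectors. Therefore each tangent plane is tangent to $\Sigma_\sigma$ for exactly one $\pm\sigma$, which depends smoothly on the plane.

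Conversely, let $g_p\in\cZ$. The set of those $\sigma$ for which $\Sigma_\sigma$ is minimal is closed, and it is non-empty because $\cA(p)$ has a maximum. Let $\sigma_0$ belong to it. By the theorem of G\'alvez and Mira \cite{GM} (see \cite{Mar}, Section 1), every minimal sphere is a member of the Zoll family. So $\Sigma_{\sigma_0}$ lies in a smooth three-parameter family of distinct minimal spheres $\Sigma'$. For $\Sigma'$ near $\Sigma_{\sigma_0}$ and $\sigma$ near $\sigma_0$, write $\Sigma'=\sigma F_u(S)$. By \eqref{eqiso} and the implicit function theorem, $u$ is balanced for some $\sigma$ that depends continuously on $\Sigma'$. Then $\Sigma'=\Sigma_\sigma$, by the uniqueness in Proposition \ref{propleaves}. By invariance of domain, these $\sigma$ fill a neighbourhood of $\sigma_0$. Hence all the $\Sigma_\sigma$ are minimal, and $\cA(p)$ is constant.
\end{proof}

\subsection{The Funk transform}
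We call $\cF=D_v\cA(p)$ the \textit{Funk transform}, and we put $\cF'=D_\lambda\cA(p)$. We will split both into a part coming from the helicoid and a remainder.

Let $L\ge2$ be a constant, to be fixed in the proof of Proposition \ref{propL2}, and assume $\ep\le1/L$. Let $\chi_L(x)=\chi(|x|/L)$, where $\chi$ is a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\M$ be the M\"obius band $(\R\times\R/2\pi\Z)/\iota$, with the measure $dy=dx\,dt$, and let $b_\sigma=\pi\circ F_{u_\sigma}$. For a weight $w$ supported in $|x|\le2L$ and a kernel $\rho$, define
\begin{align*}
\cC_wf(\sigma o)&=\int_{\M}f(\sigma b_\sigma(y))\,w(\sigma,y)\,dy,\\
\cR_\rho f(\sigma o)&=\int_{\C}f(\sigma[1:\ep W])\,\rho(\sigma,W)\,d\mu(W),\qquad d\mu=\frac{dA(W)}{(1+|W|^2)^2}.
\end{align*}
We identify $\{|W|\ge1\}$ with the end $x\ge1$ by $q=1/W$. Derivatives of $\rho$ are measured with $\hat\gamma$ there, and with $|dW|^2$ on the unit disc. Finally, put
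\[
w_\ell(x)=\ell\,(1+\ell^2x^2)^{-3/2}.
\]

\begin{lem}\label{lemFunk}
We have $\cF=\cC_w+\cR_{\rho}$, with $\rho=\rho_1+\ep^2\rho_2$, where:
\begin{itemize}
\item[$i)$] $\ep^{-1}(w-\chi_Lw_\ell)$ is tame, for $\ell=e^{\lambda(\sigma o)}$.
\item[$ii)$] $\rho_1$ is supported in $|W|\ge L$ and is tame, with constants independent of $L$.
\item[$iii)$] $\rho_2$ is tame.
\end{itemize}
Similarly, $\cF'=\cC_{w'}+\cR_{\rho'}$ with $w'$ and $\rho'$ tame. Moreover,
\[
\cF1=2\pi,\qquad \cF'1=\pi+O(\ep).
\]
\end{lem}

\begin{proof}
When $p$ varies, the variation of $u_\sigma$ is balanced, so by \eqref{eqLS} it does not contribute to the derivative of the area. We may therefore keep the surface fixed.

Let $b=\sigma b_\sigma$ and $\beta=(\sigma F_{u_\sigma})^*\eta$. In positive coordinates on $S$, the area element of $\ep^{-2}g_p$ is $\sqrt{J^2+|V|^2}$. Here $J$ is the signed Jacobian of $b$ and $V=\beta_1\partial_2b-\beta_2\partial_1b$, both measured with $\ep^{-2}h$. Put $\nu=J/\sqrt{J^2+|V|^2}$. This agrees with the earlier definition on the end $x\geq 1$, and it is the vertical component of a unit normal.

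Adding $f$ to $v$ adds $b^*(*df)$ to $\beta$, and hence adds $-J\nabla f$ to $V$. So the area element varies by $-\nu\,df(V)$, that is, by $\nu\,d(f\circ b)\wedge\beta$. By Stokes' theorem,
\begin{equation}\label{eqF}
\cF f(\sigma o)=-\frac12\int_S(f\circ b)\,d(\nu\beta)+\int_Bf\,\Omega.
\end{equation}
In particular $\cF1=\int_B\Omega=2\pi$.

Split the first integral using $\chi_L$, and define $w$ by $w\,dt\wedge dx=-\chi_L\,d(\nu\beta)$. On the helicoid, $\beta=dt$ and $\nu=\ell x/\sqrt{1+\ell^2x^2}$, so that $-d(\nu\beta)=w_\ell\,dt\wedge dx$. Now $i)$ follows from \eqref{eqcore} and \eqref{equ}. The two ends contribute equally, and $d\beta=b^*\Omega$. So the rest of \eqref{eqF} is
\[
-\int_{x\ge1}(f\circ b)(1-\chi_L)\,d\big((\nu-1)\beta\big)+\int_B\chi_L(|W|)\,\sigma^*(f\Omega).
\]
These two terms define $\rho_1$ and $\ep^2\rho_2$. By \eqref{eqN} and \eqref{equ}, the density of $d((\nu-1)\beta)$ with respect to $dA_\gamma$ is tame. The $\hat\gamma$-derivatives of $\chi_L$ are bounded independently of $L$, because $\ep\le1/L$. This gives $ii)$, and $iii)$ is clear.

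Adding $f$ to $\lambda$ varies the metric by $2f$ times its horizontal part, whose trace on the surface is $1+\nu^2$. Hence
\[
\cF'f(\sigma o)=\frac12\int_S(f\circ b)(1+\nu^2)\,dA-2\int_Bf\,dA_{\ep^{-2}h},
\]
where $dA$ is induced by $\ep^{-2}g_p$. Split both integrals as before. On the end they combine into the density $e^{2\lambda}\varpi^{-4}(1-\nu)^2/\nu$. This is a smooth function of $(\varpi^2,\lambda,\varpi\beta)$. So it is tame, and it differs by $O(\ep/\varpi)$ from its value on the helicoid. Therefore $\cF'1$ differs by $O(\ep)$ from
\[
2\pi\int_0^\infty\frac{(\sqrt{1+s^2}-s)^2}{\sqrt{1+s^2}}\,ds=\pi.\qedhere
\]
\end{proof}

Let $X_1,X_2,X_3$ be an orthonormal basis of $\mathfrak{su}(2)$. From now on they act on $B$ as rotation fields, and on $G$ by left multiplication. The velocity of the point $\sigma b_\sigma(y)$ along $X_i$ is $X_i+\sigma_*(X_ib_\sigma)$. Write the last term as $\sum_lE_{il}X_l$, with the coefficients of least norm. By \eqref{eqgraph} and \eqref{equ}, the matrix $\ep^{-1}E(\sigma,y)$ is tame.

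Fix $k\ge1$ and put $\Theta=(1+\|p\|_{C^{k+m_0}})^{1/k}$. For a word $X^\alpha$ of length $j\le k$ in the $X_i$, differentiation under the integral sign gives
\begin{equation}\label{eqcomm}
X^\alpha\cF f=\sum_{|\alpha'|=j}\cC_{w_{\alpha\alpha'}}X^{\alpha'}f+\cR_\rho X^\alpha f+\sum_{|\alpha'|<j}\big(\cC_{w_{\alpha\alpha'}}+\cR_{\rho_{\alpha\alpha'}}\big)X^{\alpha'}f.
\end{equation}
The top order weights form the matrix $w\,(I+E)^{\otimes j}$. In general, $w_{\alpha\alpha'}$ and $\rho_{\alpha\alpha'}$ are sums of products of derivatives of tame functions, with $j-|\alpha'|$ derivatives in all. By interpolation,
\begin{equation}\label{eqweights}
\|w_{\alpha\alpha'}\|_{C^{m_1}}+\|\rho_{\alpha\alpha'}\|_{C^{m_1}}\le C_k\Theta^{j-|\alpha'|}.
\end{equation}
The same applies to $\cF'$. Interpolating once more, we obtain
\begin{equation}\label{eqFtame}
\|\cF f\|_{C^k}+\|\cF'f\|_{C^k}\le C_k\big(\|f\|_{C^k}+\|p\|_{C^{k+m_0}}\|f\|_{C^0}\big).
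\end{equation}

We can now prove the expansion \eqref{eqheur}.

\begin{prop}\label{propexpansion}
For every $k$, $\|d\cA(p)\|_{C^k}\le C_k(1+\|p\|_{C^{k+m_0}})$. Moreover,
\[
\big\|d\big(\cA(p)-\pi\lambda-2\pi v\big)\big\|_{C^0}\le C\ep.
\]
\end{prop}

\begin{proof}
The construction is equivariant: $\cA(p)\circ\sigma=\cA(p\circ\sigma)$. Differentiating,
\[
X_i\cA(p)=\cF'(X_i\lambda)+\cF(X_iv).
\]
The first estimate follows from \eqref{eqFtame}. In the integrals that define $\cC$ and $\cR$, the function $f$ is evaluated at distance $O(\ep/\varpi)$ from $\sigma o$ on the ends, and $O(\ep)$ elsewhere. Since $\int_S\varpi^{-1}\le C$, we get $|\cF f-f\,\cF1|\le C\ep\|f\|_{C^1}$, and likewise for $\cF'$. The second estimate now follows from Lemma \ref{lemFunk}.
\end{proof}

\subsection{The inverse of the Funk transform}
At scale $\ep$, the operator $\cC_w$ has the form
\[
\cI_{\Phi,w}f(\zeta)=\int_{\M}f(\Phi(\zeta,y))\,w(\zeta,y)\,dy,\qquad\zeta\in\C,
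\]
with $\Phi$ close to $\Phi_0(\zeta,x,t)=\zeta+xe^{-it}$. In the next lemma, $\Phi-\Phi_0$ and $w$ are smooth on $\C\times\{|x|\le2L+1\}$ with bounded derivatives, and $w$ is supported in $|x|\le2L$. The proof is in the Appendix.

\begin{lem}\label{lemFIO}
There is a universal integer $m_1\ge 2$, and there are constants $C_0$ and $L_0$ depending only on $R$, with the following property. For each $L\ge L_0$ there is $\delta>0$ such that, if $\|\Phi-\Phi_0\|_{C^{m_1}}\le\delta$, then $\cI=\cI_{\Phi,w}$ satisfies:
\begin{itemize}
\item[$a)$] $\|\cI f\|_{H^1}\le C_L\|w\|_{C^{m_1}}\|f\|_{L^2}$.
\item[$b)$] If $\|w-\chi_Lw_\ell\|_{C^{m_1}}\le\delta$ for a constant $\ell$ with $|\log\ell|\le R$, then $\cI:L^2(\C)\to H^1(\C)$ is invertible and $\|\cI^{-1}\|\le C_0$.
\item[$c)$] Let $w$ take values in square matrices, with $\|w\|_{C^{m_1}}\le K$, and with $|w^{-1}|\le K$ for $|\zeta|\le2$, $|x|\le1$. Then, for vector-valued $f\in L^2$,
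\[
\|f\|_{L^2(|\zeta|<1)}\le C\big(\|\cI f\|_{H^1}+\|f\|_{H^{-1}}\big),
\]
where $C$ depends on $K$, $L$ and the size of the matrices. If $\cI f$ lies in every Sobolev space, then $f$ is smooth for $|\zeta|<1$.
\end{itemize}
\end{lem}

Let $H^1_\ep$ denote $H^1(B)$ with the norm $\|f\|_{L^2}+\ep\|df\|_{L^2}$.

\begin{prop}\label{propL2}
For arbitrary weights and kernels, as operators from $L^2(B)$ to $H^1_\ep$,
\begin{equation}\label{eqbounded}
\|\cC_w\|\le C\|w\|_{C^{m_1}},\qquad\|\cR_\rho\|\le C\|\rho\|_{C^1}.
\end{equation}
The Funk transform $\cF:L^2(B)\to H^1_\ep$ is invertible, and $\|\cF^{-1}\|\le C$.
\end{prop}

\begin{proof}
\textit{The remainder.} Apply the Cauchy--Schwarz inequality in $W$ and integrate over $\sigma\in G$. This gives
\[
\|\cR_\rho f\|_{L^2}\le C\sup_\sigma\|\rho(\sigma,\cdot)\|_{L^2(\mu)}\,\|f\|_{L^2}.
\]
In the coordinate $W$, the field $\ep X_i$ has the form $(c+ic'\ep W+\bar c\,\ep^2W^2)\partial_W$. So it has bounded divergence with respect to $\mu$, and bounded length in the metric used to differentiate $\rho$. Differentiate $\cR_\rho f$ along $\sigma e^{sX_i}$, multiply by $\ep$, and integrate by parts in $W$. The result is an integral of the same type, whose kernel is bounded by $C\|\rho\|_{C^1}$ and is supported where $\rho$ is. This proves the second bound in \eqref{eqbounded}. Since $\mu\{|W|\ge L\}\le\pi L^{-2}$, it also shows that the kernel of Lemma \ref{lemFunk} satisfies
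\begin{equation}\label{eqtail}
\|\cR_\rho\|\le C/L+C_L\ep^2,\qquad\text{with $C$ independent of $L$}.
\end{equation}

\textit{The helicoidal part.} Given $\sigma_0\in G$, use the chart $\zeta\mapsto\sigma_0[1:\ep\zeta]$ of $B$ and the section
\[
\sigma(\zeta)=\frac{\sigma_0}{\sqrt{1+\ep^2|\zeta|^2}}\begin{pmatrix}1&-\ep\bar\zeta\\ \ep\zeta&1\end{pmatrix}.
\]
In this chart $\cC_w=\cI_{\Phi,w}$, where
\[
\Phi=\frac{\zeta+W}{1-\ep^2\bar\zeta W},\qquad W=(x+i\kappa u_{\sigma(\zeta)})e^{-it}.
\]
Let $M\ge4L$. On $|\zeta|\le3M$, we have $\Phi-\Phi_0=O(\ep)$ in $C^{m_1}$. For small $\ep$, the norms of $L^2(B)$ and $H^1_\ep$ there are uniformly equivalent to $\ep$ times the Euclidean $L^2$ and $H^1$ norms. So Lemma \ref{lemFIO} $a)$ and a covering of bounded multiplicity give the first bound in \eqref{eqbounded}.

Now let $w$ be the weight of Lemma \ref{lemFunk}. Choose functions $\vartheta_j$ on $B$ with $\sum\vartheta_j^2=1$, each supported in the disc $|\zeta|\le M$ of one of these charts. We may assume that their $\zeta$-derivatives of positive order are $O(1/M)$, and that the discs $|\zeta|\le3M$ overlap a bounded number of times. In the $j$-th chart, keep $(\Phi,w)$ for $|\zeta|\le2M$, and interpolate to $(\Phi_0,\chi_Lw_\ell)$ for $|\zeta|\ge3M$, where $\ell=e^{\lambda(\sigma_0o)}$. If $\ep$ is small in terms of $L$ and $M$, then Lemma \ref{lemFIO} $b)$ applies to the resulting operator $\cI_j$.

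The operator $P=\sum\vartheta_j\cI_j^{-1}\vartheta_j:H^1_\ep\to L^2$ has norm at most a constant $C_1$ independent of $L$ and $M$. Since $|\Phi-\zeta|\le2L+1$ on the support of $w$,
\[
\cC_wP-I=\sum[\cI_j,\vartheta_j]\,\cI_j^{-1}\vartheta_j,\qquad P\cC_w-I=\sum\vartheta_j\cI_j^{-1}\,[\vartheta_j,\cI_j].
\]
The commutator $[\cI_j,\vartheta_j]$ is an operator of the same type with weight $(\vartheta_j\circ\Phi-\vartheta_j)w$. It involves only the disc $|\zeta|\le2M$, and by Lemma \ref{lemFIO} $a)$ its norm is at most $C_L/M$. For large $M$ both sums therefore have norm at most $1/2$. Then $\cC_w$ is invertible and $\|\cC_w^{-1}\|\le2C_1$.

We choose first $L$, so that $C/L\le1/(8C_1)$ in \eqref{eqtail}, then $M$, and then the upper bound for $\ep$, so that $\|\cR_\rho\|\le1/(4C_1)$. It follows that $\cF$ is invertible and $\|\cF^{-1}\|\le4C_1$.
\end{proof}

\begin{prop}\label{proptame}
$\cF:C^\infty(B)\to C^\infty(B)$ is bijective, and for every $k$
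\[
\|\cF^{-1}\phi\|_{H^k}\le C_k\big(\|\phi\|_{H^{k+1}}+\|p\|_{C^{k+m_0}}\|\phi\|_{H^1}\big).
\]
\end{prop}

\begin{proof}
Let $\phi$ be smooth and $f=\cF^{-1}\phi\in L^2$. The operator $\cR_\rho$ has a smooth kernel, so $\cC_wf$ is smooth. The weight $w$ is positive for $|x|\le1$. Hence $f$ is smooth, by Lemma \ref{lemFIO} $c)$ applied in the charts above, with $w$ and $f$ cut off away from the centre.

Let $\Theta$ be as in \eqref{eqweights}. We claim that, for $0\le j\le k$,
\begin{equation}\label{eqstep}
\|f\|_{H^j}\le C_k\Big(\|\phi\|_{H^{j+1}}+\sum_{i<j}\Theta^{j-i}\|f\|_{H^i}\Big).
\end{equation}
The case $j=0$ is Proposition \ref{propL2}. For $j\ge1$, let $U=(X^\alpha f)_{|\alpha|=j}$. By \eqref{eqcomm}, \eqref{eqweights} and \eqref{eqbounded}, the $H^1_\ep$ norm of
\begin{equation}\label{eqtop}
\cC_{w(I+E)^{\otimes j}}U+\cR_\rho U
\end{equation}
is bounded by the right-hand side of \eqref{eqstep}.

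The $C^{m_1}$ norm of $w((I+E)^{\otimes j}-I)$ is at most $C_k\ep$. So \eqref{eqtop} differs from $\cF U$ by at most $C_k\ep\|U\|_{L^2}$ in $H^1_\ep$. If $\ep$ is less than some $\ep_k>0$, this error can be absorbed, and Proposition \ref{propL2} gives \eqref{eqstep}.

If $\ep\ge\ep_k$, the constants are allowed to depend on $1/\ep$. The matrix $w(I+E)^{\otimes j}$ has $C^{m_1}$ norm at most $C_k$. Its inverse is bounded by $C_k$ for $|x|\le1$, since $|E|\le1/2$. Lemma \ref{lemFIO} $c)$, applied in finitely many charts, gives
\[
\|U\|_{L^2}\le C_k\big(\|\cC_{w(I+E)^{\otimes j}}U\|_{H^1}+\|f\|_{H^{j-1}}\big).
\]
The kernel of $\cR_\rho$ on $B\times B$ has $C^2$ norm at most $C_k$, so $\|\cR_\rho U\|_{H^1}\le C_k\|f\|_{H^{j-1}}$. This proves \eqref{eqstep} in this case as well.

By induction and interpolation,
\[
\|f\|_{H^k}\le C_k\sum_{j\le k}\Theta^{k-j}\|\phi\|_{H^{j+1}}\le C_k\big(\|\phi\|_{H^{k+1}}+\Theta^k\|\phi\|_{H^1}\big).\qedhere
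\]
\end{proof}

\subsection{The Nash--Moser framework}
We need a version of the Nash--Moser theorem in which the smallness condition depends only on the constants in the estimates. Write $\|\cdot\|_s$ for the norm of $H^s(B)$. The following is Saint Raymond's theorem \cite{SR}, stated for this scale. Its proof uses only the usual smoothing operators.

\begin{thm}[Saint Raymond]\label{thmNM}
Let $m$ be a positive integer, $\delta>0$ and $v_0\in C^\infty(B)$. Let $\Lambda$ be a twice differentiable map into $C^\infty(B)$, defined for smooth $v$ with $\|v-v_0\|_{3m}\le\delta$. Suppose that $D\Lambda(v)$ has a right inverse $\Psi(v)$, and that for all such $v$ and all integers $s\ge m$,
\begin{gather*}
\|\Lambda(v)\|_s\le C_s(1+\|v\|_{s+m}),\qquad\|D\Lambda(v)f\|_{2m}\le C\|f\|_{3m},\\
\|D^2\Lambda(v)(f_1,f_2)\|_{2m}\le C\|f_1\|_{3m}\|f_2\|_{3m},\\
\|\Psi(v)\phi\|_s\le C_s\big(\|\phi\|_{s+m}+\|v\|_{s+m}\|\phi\|_{2m}\big).
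\end{gather*}
Then $\Lambda$ has a zero, provided that $\|\Lambda(v_0)\|_{2m}$ is smaller than a positive number that depends only on $m$, $\delta$, and upper bounds for finitely many of these constants and of the norms of $v_0$.
\end{thm}

\begin{prop}\label{propsolve}
Let $(\lambda_j,v_j)$ converge in $C^\infty$ to an element of $\cU$. Let $\cA_j$ be the area operator for a value $\ep_j$ of $\ep$, and suppose that $\cA_j(\lambda_j,v_j)-c_j\to0$ in $C^\infty$ for some constants $c_j$. Then, given $k$ and $\delta>0$, for all large $j$ there is a smooth function $\tilde v_j$ with
\[
\cA_j(\lambda_j,\tilde v_j)=c_j,\qquad\|\tilde v_j-v_j\|_{C^k}\le\delta.
\]
\end{prop}

\begin{proof}
Take $m\ge m_0+3$ with $3m\ge k+2$. We apply Theorem \ref{thmNM} to $\Lambda(v)=\cA_j(\lambda_j,v)-c_j$, on an $H^{3m}$ ball around $v_j$ of small fixed radius. It suffices to check its four estimates with constants independent of $j$.

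The bound on $D\Lambda=\cF$ is \eqref{eqFtame}, and the bound on $\Psi=\cF^{-1}$ is Proposition \ref{proptame}. Integrating $\cF$ along a segment from $v_j$ bounds $\|\Lambda(v)\|_{C^0}$, and Proposition \ref{propexpansion} bounds the derivatives of $\Lambda(v)$.

For the second derivative, let $\|f_2\|_{3m}=1$ and apply Proposition \ref{propleaves} to $(\lambda_j,v+sf_2)$, with $s$ as a parameter. This family is bounded in $C^{3m-2}$, and $3m-2\ge2m+1+m_0$. So $b_\sigma$, $w$ and $\rho$ have bounded derivatives up to order $2m+1$ in $(s,\sigma)$. Differentiating $\cC_wf_1+\cR_\rho f_1$, we get
\begin{equation}\label{eqsecond}
\|D_v^2\cA\,(f_1,f_2)\|_{2m}\le C\|f_1\|_{3m}\|f_2\|_{3m},
\end{equation}
where $C$ depends only on $m$ and on a bound for $\|p\|_{3m}$.
\end{proof}

\section{Uniqueness and applications}\label{secproofs}

Fix $m=m_0+3$ and $r=6m+1$.

\begin{prop}\label{propunique}
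Given $R$, the following holds for all small $\ep$. If $(\lambda,v_1)$ and $(\lambda,v_2)$ have $C^r$ norm at most $R$, and $\cA(\lambda,v_1)$ and $\cA(\lambda,v_2)$ are constant, then $v_2-v_1$ is constant.
\end{prop}

\begin{proof}
After enlarging $R$, we may assume that $f=v_2-v_1$ has mean zero. By Proposition \ref{propexpansion}, $\|df\|_{C^0}\le C\ep$. Interpolating with the $C^r$ bound, we see that $\|f\|_{6m}$ is uniformly small when $\ep$ is small.

Let $\cF$ be the Funk transform at $(\lambda,v_1)$, and let $2\pi c$ be the constant $\cA(\lambda,v_2)-\cA(\lambda,v_1)$. Since $\cF1=2\pi$, Taylor's formula and \eqref{eqsecond} give $\|\cF(f-c)\|_{1}\le C\|f\|_{3m}^2$. By Proposition \ref{propL2} and interpolation,
\[
\|f\|_0\le\|f-c\|_0\le C\|f\|_{3m}^2\le C\|f\|_0\|f\|_{6m}.
\]
Hence $f=0$ for small $\ep$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
A $C^r$ bound on $\Omega$ gives a $C^r$ bound on $v$ modulo constants. So, after enlarging $R$, all the pairs $(\lambda,v)$ considered below have $C^r$ norm less than $R$.

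By Proposition \ref{propexpansion} and interpolation, $d\cA(\lambda,-\lambda/2)\to0$ in $C^\infty$ as $\ep\to0$, uniformly for $\lambda\in\mathcal K$. Apply Proposition \ref{propsolve} to arbitrary sequences $\ep_j\to0$ and convergent sequences $\lambda_j\in\mathcal K$, with $v_j=-\lambda_j/2$. It follows that there is $\ep_0>0$ such that, for all $\lambda\in\mathcal K$ and $\ep<\ep_0$, some smooth function $v_{\lambda,\ep}$ with $\|v_{\lambda,\ep}+\lambda/2\|_{C^r}\le1$ makes $\cA$ constant. Put
\[
\eta_{\lambda,\ep}=\eta_0+\pi^*(*dv_{\lambda,\ep}).
\]
After decreasing $\ep_0$, items $i)$ and $ii)$ follow from Propositions \ref{propcriterion} and \ref{propunique}.

In Proposition \ref{propsolve}, we may take $k\ge r$ arbitrarily large and $\delta$ arbitrarily small. By Proposition \ref{propunique}, the resulting solutions agree with $v_{\lambda,\ep}$ up to constants. Hence $dv_{\lambda,\ep}\to-d\lambda/2$ in $C^\infty$, and the curvature converges to $\frac12K_hdA_h$. Finally, let $(\lambda_j,\ep_j)\to(\lambda,\ep)$ with $0<\ep<\ep_0$. The same argument, with $v_j=v_{\lambda,\ep}$ for all $j$, shows that $dv_{\lambda_j,\ep_j}\to dv_{\lambda,\ep}$ in $C^\infty$. This proves $iii)$.
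\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Identify $(\S^2,h)$ with $(B,e^{2\lambda}h_0)$, and let $g_\ep$ be the metric defined by $\eta_{\lambda,\ep}$. Item $i)$ holds by definition, and it implies the Gromov--Hausdorff convergence. Item $ii)$ follows from Proposition \ref{propcriterion}, because the antipodal map is an isometry that preserves each $\Sigma_\sigma$.

Write $\Omega=f\,dA_h$. By O'Neill's formulas, the components of the curvature tensor of $g_\ep$ in an adapted orthonormal frame are linear combinations of $K_h$, $\ep^2f^2$ and the components of $\ep\,df$. These are bounded as $\ep\to0$.

The part $|x|\le1$ of $\Sigma_\sigma$ has area $O(\ep^2)$. Each end projects diffeomorphically onto the complement of a disc of radius $O(\ep)$, and its area element is $\nu^{-1}dA_h$. Here $\nu^{-1}=1+O(\varpi^2)$ and $dA_h=\ep^2e^{2\lambda}\varpi^{-4}dA_\gamma$. Therefore $\area(\Sigma_\sigma)=2\area(B,h)+O(\ep^2|\log\ep|)$.
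\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Apply Theorem \ref{thmB} to $\mathcal K=\{s\lambda:0\le s\le1\}$, and fix a small $\ep$. All equators are minimal in the Berger metrics $\pi^*h_0+\tau^2\eta_0^2$ (see \cite{Amb}), so these metrics lie in $\cZ$. As $\tau$ decreases from $1$ to $\ep$, they join the canonical metric to the connection metric of $(h_0,\eta_0,\ep)$. By Proposition \ref{propunique}, $\eta_{0,\ep}=\eta_0$. We continue along the connection metrics of $(e^{2s\lambda}h_0,\eta_{s\lambda,\ep},\ep)$. The endpoint is within Gromov--Hausdorff distance $\pi\ep$ of $(\S^2,h)$. The whole path, with its Zoll families, descends to $\RP^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Choose $h$ of area $2\pi$ and diameter greater than $N$, with $N$ disjoint simple closed geodesics along which $K_h<-N$. A long thin sphere of revolution with $N$ necks will do. The diameter of $g_\ep$ is at least that of $h$. With $f$ as above, its scalar curvature is $2K_h-\frac12\ep^2f^2$.

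The preimage under $\pi$ of each of the geodesics is an embedded minimal torus. The Ricci curvature in its normal direction is $K_h-\frac12\ep^2f^2$, and its second fundamental form has squared norm $\frac12\ep^2f^2$. So its Jacobi operator is $\Delta+K_h$, and it is strictly stable. The area of the spheres in the Zoll family tends to $4\pi$. For small $\ep$, a rescaling by a factor close to $1$ makes it equal to $4\pi$ and preserves the strict inequalities.
\end{proof}

\section*{Appendix}

We prove Lemma \ref{lemFIO}. Write $S^n_{1,0}$ for the usual symbol classes on $\C\times\C$, with estimates uniform in $\zeta$. For a real phase $\varphi$ such that $\varphi-\langle\xi,\zeta\rangle$ is small in finitely many seminorms of $S^1_{1,0}$, put
\[
T_af(\zeta)=(2\pi)^{-2}\int e^{i\varphi(\zeta,\xi)}a(\zeta,\xi)\hat f(\xi)\,d\xi.
\]
We use the following standard facts (\cite{Kum}, Chapter 10, Sections 1 and 2). If $a\in S^n_{1,0}$, then $T_a:H^{s+n}\to H^s$ is bounded. The products $T_aT_a^*$ and $T_a^*T_a$ are pseudo-differential operators of order $2n$. Their principal symbols are $aa^*$ and $a^*a$, transported to the points $(\zeta,\nabla_\zeta\varphi)$ and $(\nabla_\xi\varphi,\xi)$ respectively, and multiplied by positive Jacobian factors. Each estimate involves only finitely many seminorms of $a$ and of $\varphi-\langle\xi,\zeta\rangle$.

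The amplitudes of the two products are obtained by the substitutions
\[
\xi\mapsto\int_0^1\nabla_\zeta\varphi\big(\zeta'+s(\zeta-\zeta'),\xi\big)\,ds,\qquad \zeta\mapsto\int_0^1\nabla_\xi\varphi\big(\zeta,\xi'+s(\xi-\xi')\big)\,ds,
\]
which are close to the identity. So these products, unlike $T_a$ itself, depend continuously on $(\varphi,a)$ in operator norm.

\begin{proof}[Proof of Lemma \ref{lemFIO}]
For $|\xi|=1$, the function
\[
y\mapsto\langle\xi,\Phi_0(\zeta,y)\rangle=\langle\xi,\zeta\rangle+x\cos(t+\arg\xi)
\]
has exactly one critical point in $\M$. It lies on $x=0$, and the determinant of the Hessian there is $-1$. So, for small $\delta$, the function $\langle\xi,\Phi(\zeta,\cdot)\rangle$ has exactly one critical point $y(\zeta,\xi)$ in $|x|\le2L$. It is non-degenerate, lies in $|x|<1$, and is homogeneous of degree zero in $\xi$.

Put $\varphi(\zeta,\xi)=\langle\xi,\Phi(\zeta,y(\zeta,\xi))\rangle$ for $|\xi|\ge1$, and interpolate to $\langle\xi,\zeta\rangle$ near $\xi=0$. By Fourier inversion, $\cI=T_a$ with
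\[
a(\zeta,\xi)=e^{-i\varphi(\zeta,\xi)}\int_{\M}e^{i\langle\xi,\Phi(\zeta,y)\rangle}w(\zeta,y)\,dy.
\]
By the Morse lemma and the method of stationary phase with parameters (\cite{Hor}, Section 7.7), $a\in S^{-1}_{1,0}$, and for $|\xi|\ge1$
\[
a=c(\zeta,\xi)\,|\xi|^{-1}\,w(\zeta,y(\zeta,\xi))\mod S^{-2}_{1,0},
\]
where $c$ is close to $2\pi$. The symbol $a$ is linear in $w$. In each seminorm, $a$, the remainder and $\varphi-\langle\xi,\zeta\rangle$ depend continuously on finitely many derivatives of $(\Phi,w)$. We take $m_1$ large enough to control the finitely many seminorms used in this proof. Item $a)$ follows at once.

For $c)$, consider $P=\cI^*\cI+\sum_j(\partial_j\cI)^*(\partial_j\cI)$. Each $\partial_j\cI$ is of the form $T_{a_j}$ with $a_j\in S^0_{1,0}$. So $P$ is a pseudo-differential operator of order zero. By the formula for $a$, it is elliptic over $|\zeta|\le3/2$, with constants controlled by $K$ and $L$. Also $\|Pf\|_{L^2}\le C\|\cI f\|_{H^1}$. A local parametrix for $P$ gives both assertions.

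For $b)$, note that $\cI_{\Phi_0,\chi_Lw_\ell}$ is the convolution with $\chi_L(|\zeta|)\,\ell^2\mathsf k(\ell\zeta)$, where
\[
\mathsf k(\zeta)=|\zeta|^{-1}(1+|\zeta|^2)^{-3/2}.
\]
Both $s^{-1/2}$ and $(1+s)^{-3/2}$ are Laplace transforms of positive measures. So $\mathsf k$ is an integrable positive superposition of Gaussians, and $\hat{\mathsf k}$ is continuous and strictly positive. Moreover, $\mathsf k$ differs from a cut-off of $|\zeta|^{-1}$ by a function in $W^{1,1}$. Hence $|\xi|\,\hat{\mathsf k}(\xi)\to2\pi$ as $|\xi|\to\infty$.

The part of the kernel removed by $\chi_L$ has $W^{1,1}$ norm $O(L^{-2})$. Therefore, for $L\ge L_0$, the multiplier of the convolution is at least $c_0(1+|\xi|^2)^{-1/2}$, where $L_0$ and $c_0>0$ depend only on $R$.

The operators $P:L^2\to L^2$ and $\cI\cI^*:H^{-1}\to H^1$ depend continuously on $(\Phi,w)$. So, for small $\delta$,
\[
\|\cI f\|_{H^1}\ge\frac{c_0}2\|f\|_{L^2},\qquad\|\cI^*f\|_{L^2}\ge\frac{c_0}2\|f\|_{H^{-1}}.
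\]
Thus $\cI:L^2\to H^1$ is invertible, and we may take $C_0=2/c_0$.
\end{proof}

\end{document}
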